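\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mdframed}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vd}{\mathbf{d}}
\newcommand{\ve}{\mathbf{e}}
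\newcommand{\vg}{\mathbf{g}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vxi}{\bm{\xi}}
\newcommand{\vzeta}{\bm{\zeta}}
\newcommand{\vgamma}{\bm{\gamma}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mW}{\mathbf{W}}
\newcommand{\mX}{\mathbf{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lag}{lag}

\title{Optimal Complexity for Smooth Nonconvex Optimization:\\
Matching Bounds in Every Dimension $d\ge 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many gradient queries are needed to find an $\eps$-first-order
stationary point of a function on $\R^d$ whose gradient and Hessian are Lipschitz.
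For fixed smoothness constants and initial gap, the answer is
$\Theta(\min\{\eps^{-7/4},\,d^{1/3}\eps^{-3/2}\})$ for every $d\ge7$. This replaces
the $\cO(d^{1/4}\eps^{-13/8})$ bound of Jiang, Mokhtari and Patitucci by a sharp one.
More generally, we obtain the complexity up to absolute constants as a joint function
of the dimension, the accuracy, the gap, both Lipschitz constants, and a budget of
Hessian queries, which may be zero. The upper bounds are attained by known methods.
Our contribution is the lower bound, which applies to all randomized algorithms. The
factor $d^{1/3}$ was previously known to be necessary only for
$d=\Omega(\log(1/\eps))$ and with no prescribed Lipschitz constant for the gradient.
Recent algorithms show that our formula fails for $d\le5$, so $d=6$ is the only
dimension in which its validity is undecided.
\end{abstract}

\section{Introduction}

This paper concerns the number of queries needed to find an $\eps$-first-order
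stationary point (FOSP) of a nonconvex function $f:\R^d\to\R$, that is, a point with
$\|\nabla f(\vx)\|\le\eps$. If the gradient is Lipschitz, gradient descent uses
$\cO(\eps^{-2})$ queries, which is optimal in high dimension~\cite{CDHS20}. If the
Hessian is Lipschitz too, $\cO(\eps^{-7/4})$ gradients suffice~\cite{CDHS17,LL23}.
This rate is now also known to be optimal in high dimension, for
deterministic~\cite{Zho26} and randomized~\cite{ZWZ26,ZSS26} algorithms.

In lower dimension one can do better by learning curvature from gradients. Jiang,
Mokhtari and Patitucci~\cite{JMP24} reached $\cO(d^{1/4}\eps^{-13/8})$ with a
quasi-Newton method, and asked for lower bounds that apply to small and moderate $d$.
Reusing one Hessian over many steps costs $\cO(d+d^{1/2}\eps^{-3/2})$
gradients~\cite{DCJ23}. The exponent of $d$ was lowered to $1/3$ in~\cite{ABSZ25},
with logarithmic factors that were removed in~\cite{CLLZ26}.

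To describe what is known from below, let $L_1$ and $L_2$ be the Lipschitz constants
of the gradient and the Hessian, let $\Delta$ be the initial gap, and put
\begin{equation}\label{eq:KN}
K=\frac{L_1\Delta}{\eps^2},\qquad N=\frac{\sqrt{L_2}\,\Delta}{\eps^{3/2}} .
\end{equation}
Wu et al.~\cite{WZZ26} proved that an algorithm allowed $h$ Hessians, where $h\ge1$ is
at most a small multiple of $N$, needs $\Omega(\min\{d^{1/3}N,N^{3/2}/\sqrt h\})$
gradients. Their theorem requires $d\ge C\log N$ and prescribes no value of $L_1$,
and they leave fixed dimension open. Zhou, Liu and Suzuki~\cite{ZLS26} proved the
lower bound $\Omega(K)$ for every $d\ge7$ when only the gradient is Lipschitz, and
they leave higher-order smoothness open.

\medskip\noindent\textbf{Contributions.}
We prove that for all $d\ge7$, $K\ge1$ and $N>0$, the optimal number of
value-and-gradient queries is, up to absolute constant factors,
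\[
\min\Bigl\{K,\ \sqrt{K(1+N)},\ d+d^{1/3}N\Bigr\}.
\]
If $h\ge1$ of the queries may also return the Hessian, the term
$1+N+N^{3/2}/\sqrt h$ joins the minimum (Theorem~\ref{thm:main}). The upper bounds
are not new. The lower bound contains the two theorems just quoted and goes beyond
them in three ways. It covers the range $7\le d<C\log N$, and hence every fixed
$d\ge7$, under a Lipschitz Hessian. It holds with $L_1$ and $L_2$ prescribed
simultaneously, as in~\cite{JMP24}. It also shows that the additive term $d$ is
necessary, whatever the size of $N$.

\subsection{Additional Related Work}

\noindent\textbf{Origins of the techniques.}
Our hard function is a hidden descending channel that is interrupted by linear
systems. Unpredictable paths were used for stationarity lower bounds in~\cite{BM24}.
A recursively randomized channel resting on nested platforms appears in~\cite{ZLS26},
and a related multiscale path in~\cite{OPW26}. Our channel is of this type, but it
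has bounded third derivatives and can be blocked at many places. Making each unit of
descent wait for an ill-conditioned quadratic is the idea behind the block chain
of~\cite{Zho26}. The use of one singular Wishart matrix for many consecutive tasks,
with earlier tasks simulated through polynomials of the matrix, is due
to~\cite{WZZ26}. So is the overlap estimate in Lemma~\ref{lem:kernel}, which rests on
Gaussian conditioning as in~\cite{BHSW20}. The hierarchy of~\cite{WZZ26} spends new
coordinates on each level, whereas all levels of ours share the same coordinates.

\medskip\noindent\textbf{Quasi-Newton methods and very low dimension.}
Later work in the line of~\cite{JMP24} includes~\cite{Mar25,MP26}. Our lower bound
applies to any such method. Algorithms that beat gradient descent are known for
$d=2$~\cite{HZ25} and for $3\le d\le5$~\cite{OPW26}; see Section~\ref{sec:disc}.

\section{Preliminaries and Background}

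We consider twice differentiable functions $f:\R^d\to\R$ with
$f(0)-\inf f\le\Delta$ that satisfy the two conditions below. Norms are Euclidean
norms or the induced operator norms.

\begin{assumption}\label{asm:L1} The map $\nabla f$ is $L_1$-Lipschitz on $\R^d$.
\end{assumption}
\begin{assumption}\label{asm:L2} The map $\nabla^2 f$ is $L_2$-Lipschitz on $\R^d$.
\end{assumption}

A query at $\vx$ returns $f(\vx)$ and $\nabla f(\vx)$. A \emph{Hessian query} returns
$\nabla^2f(\vx)$ as well. An algorithm knows $d,L_1,L_2,\Delta,\eps$, and chooses
each query as a measurable function of the earlier answers and a random seed.

\begin{definition}
For an integer $h\ge0$, let $\cQ_h$ be the least $Q$ for which some algorithm makes
at most $Q$ queries, at most $h$ of them Hessian queries, and on every admissible $f$
queries an $\eps$-FOSP with probability at least $1/2$.
\end{definition}

Thus $\cQ_h\ge1$, and $\cQ_0$ is the gradient complexity. Allowing an unqueried
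output changes $\cQ_h$ by at most one. Rescaling the argument and the values of $f$
can turn $(\Delta,\eps)$ into any other positive pair while preserving $K$ and $N$.
Hence $\cQ_h$ depends only on $(d,K,N)$. It is nondecreasing in $K$ and $N$, and also
in $d$, because a function may ignore some of its coordinates.

We write $a\lesssim b$ or $a=\cO(b)$ when $a\le Cb$ for an absolute constant $C$, and
$a\asymp b$ when $a\lesssim b\lesssim a$. The closed ball is $\Ball(\vc,r)$. Let
$\sigma(t)=140\int_0^tv^3(1-v)^3\,dv$ on $[0,1]$, extended by $0$ to the left and by
$1$ to the right. In any dimension, let $\beta(\vy)=1-\sigma(\|\vy\|-1)$. Both
functions are $C^3$, with derivatives up to order three bounded by an absolute
constant. We have $\beta=1$ on $\Ball(0,1)$ and $\beta=0$ outside $\Ball(0,2)$. Since
$\sigma'$ increases on $[0,1/2]$ and is symmetric about $1/2$,
\begin{equation}\label{eq:steep}
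\|\nabla\beta\|\ge\min\{\beta,1-\beta\}.
\end{equation}

\subsection{Known Upper Bounds}

Define
\begin{equation}\label{eq:F}
F_h=\min\Bigl\{K,\ \sqrt{K(1+N)},\ d+d^{1/3}N,\ 1+N+\frac{N^{3/2}}{\sqrt h}\Bigr\},
\end{equation}
where the last term is omitted if $h=0$.

\begin{proposition}\label{prop:upper}
For all $d\ge1$, $K\ge1$, $N>0$ and $h\ge0$, a deterministic algorithm achieves
$\cQ_h\lesssim F_h$.
\end{proposition}

The first term comes from gradient descent and the second from~\cite{LL23}. The last
two come from~\cite{CLLZ26}, adapted to this oracle model in~\cite{WZZ26}. For
completeness, Appendix~\ref{app:upper} gives a short common proof through the
online-to-nonconvex conversion used in~\cite{CMO23,JMP24,CLLZ26}.

\section{Proposed Hard Instance}\label{sec:construction}

The hard function has variables $(s,\vy,\vx)\in\R\times\R^D\times\R^m$ with $D\ge6$.
We call $s$ \emph{time}. Section~\ref{sec:channel} builds a channel in $(s,\vy)$ that
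descends by $\cO(J)$ and passes through $J$ short segments, called gates, which are
hard to skip. Section~\ref{sec:systems} builds linear systems in $\vx$ that cost $n$
queries each. Section~\ref{sec:coupling} blocks gates with these systems, so that the
total cost is of order $nJ$.

\subsection{A Hidden Channel in Fixed Dimension}\label{sec:channel}

A \emph{well} with center $\vc$, radius $r$ and depth $a\ge0$ is the function
$\vy\mapsto a\beta((\vy-\vc)/r)$. Its \emph{core} is $\Ball(\vc,r)$ and its
\emph{support} is $\Ball(\vc,2r)$. The channel will be essentially $s-U(s,\vy)$,
where $U(s,\cdot)$ is a sum of nested wells whose total depth grows at rate $2$. This
function decreases with time in the innermost core and increases with time outside
the innermost support. Smoothness forces a well of depth $a$ to have radius
$\gtrsim\sqrt a$, and wide wells are easy to find. We therefore keep most of the depth
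in wide wells that stand still, and hide a narrow well inside them.

\medskip\noindent\textbf{Operations.}
At each time there is a list of wells. The last one is \emph{active} and the others
are \emph{platforms}. The active depth always grows at rate $2$. Apart from this,
wells change only through the following operations. For an operation that occupies
$[s_0,s_0+\ell]$, put $\theta=\sigma((s-s_0)/\ell)$.
\begin{itemize}
\item \emph{Glide to $(\vc',r')$.} The center and radius of the active well,
initially $(\vc,r)$, become $(1-\theta)(\vc,r)+\theta(\vc',r')$.
\item \emph{Split} (instantaneous). The active well, of radius $r$ and depth
$a\ge r$, is replaced by a platform of depth $a-r$ and an active well of depth $r$.
Both keep its center and radius.
\item \emph{Absorb.} The last platform, of initial depth $a_0$, passes depth
$\theta a_0$ to the active well. It is removed at the end.
\end{itemize}

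\noindent\textbf{Scales.}
Fix a real number $\bar J\ge1$. Choose $k_*\ge1$ and $r_0\in[2^{40},2^{51})$ so that
the sequence $r_{k+1}=r_k^{1.27}$ satisfies $r_{k_*}=2^{51}\bar J^{1/1.23}$. This is
done by taking roots of $r_{k_*}$ until the result is below $2^{51}$. Set
\[
\ell_k=r_k^{1.22},\qquad t_k=\lceil r_{k+1}/\ell_k\rceil,\qquad M_1=1,\qquad
M_k=\lceil (r_k/r_{k-1})^{1.23}\rceil\quad(k\ge2).
\]
Note that $400\,r_k\le\ell_k\le r_{k+1}/4$.

\medskip\noindent\textbf{Schedule.}
A \emph{call of level $k$} takes an active well of radius $r_k$ from an entry point
$\vc$ to an exit point $\vc'$. Each glide or absorption performed by the call itself
lasts $\ell_k$. A call of level $0$ is a \emph{gate}. It consists of five glides at
radius $r_0$, with targets $\vc,\vc,\vc',\vc',\vc'$, so only the third one moves the
well.

\begin{mdframed}[linewidth=1pt]
\textbf{Call of level $k\ge1$ from $\vc$ to $\vc'$}\\[3pt]
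Let $t=t_{k-1}$. Independently draw \emph{knots} $\vgamma(t),\vgamma(2t),\dots$
uniformly from $\Ball(0,r_k/4)$, and $\vzeta_1,\dots,\vzeta_{M_k}$ uniformly from
$\Ball(0,\ell_{k-1})$. Put $\vgamma(0)=0$ and interpolate $\vgamma$ linearly. Let
$\vc_0=\vc$ and $\vc_i=\vc+\vgamma(i)+\vzeta_i$ for $1\le i\le M_k$.
\begin{enumerate}
\item Split, and glide to $(\vc,r_{k-1})$.
\item For $i=1,\dots,M_k$, run a call of level $k-1$ from $\vc_{i-1}$ to $\vc_i$ (the
$i$-th \emph{child}).
\item Absorb the platform made in Step 1.
\item Glide to $(\vc',r_k)$.
\end{enumerate}
\end{mdframed}
The vectors $\vzeta_i$ hide the next few children and the knots hide the distant ones.
Consecutive points $\vc_i$ remain close enough to be joined quickly.

At time $0$ there is one well, with center $0$ and with radius and depth $r_{k_*}$.
We run Steps 1 and 2 of a call of level $k_*$, the \emph{root}, which ends at some
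time $S$. During $[-1,0]$ and $[S,S+1]$ only the active depth changes. All times,
radii and depths are deterministic. Let $U(s,\cdot)$ be the sum of the wells at time
$s$, and define
\begin{gather}
\hat s=\int_0^s\sigma(v+1)\,\sigma(S+1-v)\,dv,\qquad
V(\vy)=\int_0^{\|\vy\|}\sigma(v/r_{k_*}-1)\,dv,\notag\\
\Phi(s,\vy)=s+2\max\{\hat s-s,0\}-U(\hat s,\vy)+V(\vy).\label{eq:Phi}
\end{gather}
Here $\hat s=s$ on $[0,S]$. For other $s$, the wells at time $s$ are understood to be
those at time $\hat s$. Let $J=M_1\cdots M_{k_*}$ be the number of gates. Let $\cZ$
be the set of $(s,\vy)$ with $s>S$ and $\vy$ in the support of the active well.

\begin{lemma}\label{lem:regular}
We have $J\asymp\bar J$. Every realization of $\Phi$ is $C^3$, has second and third
derivatives of norm $\cO(1)$, and satisfies $\Phi(0,0)\le0$ and
$-\inf\Phi\lesssim J$. Moreover, $\|\nabla\Phi\|\gtrsim1$ outside $\cZ$.
\end{lemma}

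Number the gates in order, and let gate $j$ occupy $[s_j-2\ell_0,s_j+3\ell_0]$. These
intervals are disjoint, and the well moves during $[s_j,s_j+\ell_0]$. At a time
$s>s_j$, call a well \emph{old} for $j$ if it is the platform of a call containing
gate $j$, and \emph{new} otherwise. The part of the channel beyond gate $j$ is the
closed set
\[
\cB_j=\{(s,\vy):\ s\ge s_j+\ell_0,\ \vy\text{ lies in the support of a new well at
time }s\}\supset\cZ .
\]
Put $\lag_j(s)=\#\{i\ge j:s_i\le s\}$. The next lemma says that the chance of jumping
ahead decays faster than the inverse of the number of gates jumped.

\begin{lemma}\label{lem:hidden}
For each $j$ there is a fixed subfamily $\cF_j$ of the independent random vectors
above that determines the schedule up to time $s_j$ and all old wells, and such that
for every value of $\cF_j$ and every $(s,\vy)$ with $s\ge s_j$,
\[
\Pr\bigl((s,\vy)\in\cB_j\mid\cF_j\bigr)\lesssim2^{-D}\lag_j(s)^{-1.03}.
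\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:channel}.

\subsection{Many Linear Systems with One Matrix}\label{sec:systems}

Given integers $n,p\ge1$, we want $p$ systems that share a matrix of dimension
$\cO(np)$ and cost $n$ queries each. Set
\[
\nu=800n,\qquad \kappa=10^5\nu^2,\qquad \Lambda=2\cdot10^4,\qquad
\delta=1/(25\Lambda).
\]
Let $\phi$ be the polynomial of degree $n$ with
$\phi(\sin^2\vartheta)=\frac{\sin((2n+1)\vartheta)}{(2n+1)\sin\vartheta}$. Let $\psi$
be a polynomial of degree at most $C_1n$ that is within $\delta/2$ of
$t\mapsto1/(1+\kappa t)$ on $[0,1]$, where $C_1$ is an absolute integer (see
Appendix~\ref{app:systems}). Put
\[
q=(C_1+2)np,\qquad R=1000(C_1+2)p,\qquad m=\nu R\asymp np .
\]
Let $\mX\in\R^{(m-R)\times m}$ have independent standard Gaussian entries, and let
$\mW=\mX^\top\mX/(9m)$ and $\mA=\mI+\kappa\mW$. An independent vector
$\vxi\sim\mathcal N(0,\mI/R)$ defines a \emph{pair}
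\[
\vb=\frac{\phi(\mW)\vxi}{\max\{\Lambda,\|\phi(\mW)\vxi\|\}},\qquad\vu=\psi(\mW)\vb .
\]
A pair can be computed from $\vxi$ with $(C_1+1)n$ products by $\mW$. If
$\|\mW\|\le1$, then
\begin{equation}\label{eq:pair}
\|\vb\|\le1,\qquad\|\vu-\mA^{-1}\vb\|\le\delta/2 .
\end{equation}

\begin{mdframed}[linewidth=1pt]
\textbf{Matrix Game}
\begin{itemize}
\item Stage 1: the player adaptively requests at most $q$ products $\mW\vx$.
\item Stage 2: a fresh pair $(\vb,\vu)$ is drawn. The player receives $\vb$ and
adaptively requests at most $n$ more products $\mW\vx$.
\end{itemize}
\textbf{Goal:} Submit a vector $\vx\in\Ball(\vu,2\delta)$ in Stage 2. The player is
also declared the winner if $\|\mW\|>1$.
\end{mdframed}

\begin{lemma}\label{lem:game}
Every randomized player wins with probability at most $0.06$.
\end{lemma}

The proof is in Appendix~\ref{app:systems}.

\subsection{Locking the Gates}\label{sec:coupling}

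We divide time into \emph{phases}. Phase $l$ is a closed interval that carries an
independent matrix $\mW_l$, a weight $\mu_l(s)\in[0,1]$ supported in the interval,
and $p$ \emph{locked} gates during which $\mu_l=1$. We use two designs.
\begin{itemize}
\item \emph{One phase.} Take $p=J$ and $\mu_1\equiv1$ on $\R$, and lock every gate.
\item \emph{Many phases.} Take $p=n^2$ and assume $J\ge3p$. Form
$\lfloor J/(3p)\rfloor$ disjoint groups of $3p$ consecutive gates, and lock the middle
$p$ gates of each group. If group $l$ spans the interval $[s^-,s^+]$, put
$\mu_l(s)=\sigma((s-s^-)/p)\,\sigma((s^+-s)/p)$.
\end{itemize}
In both designs at least $J/6$ gates are locked. Each locked gate $j$ gets a pair
$(\vb_j,\vu_j)$, formed from the matrix of its phase and its own vector $\vxi_j$. If
$\|\mW_l\|>1$, we replace $\mW_l$ and its pairs by zero, so that \eqref{eq:pair}
always holds.

Let $\vz_j$ be the entry point of gate $j$, and write $v=(s-s_j)/\ell_0$. Define
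\begin{align*}
g_j(s,\vy)&=\sigma(v+1)\,\sigma(2-v)\cdot(\text{the active well at time $s$,
evaluated at }\vy),\\
w_j(s,\vy)&=\sigma(v+2)\,\sigma(3-v)\,\beta((\vy-\vz_j)/r_1).
\end{align*}
Adding $g_j$ to $\Phi$ erases the active well while it moves in gate $j$. The weight
$w_j$ equals $1$ on $\supp g_j$ and will expose $\vb_j$. To control large $\vx$, let
$\varrho(t)=\int_0^t\beta(v/3)\,dv$, and define $\chi$ by $\chi(0)=1$ and
$t^2\chi(t)=t^2+(4-t^2)\sigma(t-1)$. For a large absolute constant $\lambda$, the hard
function is
\begin{equation}\label{eq:f}
\begin{split}
f(s,\vy,\vx)={}&\lambda\Phi(s,\vy)+\frac12\|\vx\|^2
+\frac\kappa2\,\chi\Bigl(\frac{\|\vx\|}{\kappa}\Bigr)\sum_l\mu_l(s)\,\vx^\top\mW_l\vx\\
&+\sum_{j\text{ locked}}\Bigl[\lambda g_j(s,\vy)
\Bigl(1-\beta\Bigl(\frac{\vx-\vu_j}{\delta}\Bigr)\Bigr)
-w_j(s,\vy)\,\varrho(\vb_j^\top\vx)\Bigr].
\end{split}
\end{equation}
The passage through a locked gate is thus invisible unless $\vx$ nearly solves the
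system of that gate.

\begin{lemma}\label{lem:f}
Every realization of $f$ is $C^3$ and satisfies $\|\nabla^2f\|\lesssim n^2$,
$\|\nabla^3f\|\lesssim1$ and $f(0)-\inf f\lesssim J$. Every $(\delta/2)$-FOSP of $f$,
or of $\lambda\Phi$, has $(s,\vy)\in\cZ$.
\end{lemma}

The proof is in Appendix~\ref{app:f}.

\begin{remark}
The exponent $1/3$ can be read off from the construction. With a Lipschitz Hessian,
exchanging a matrix of norm $n^2$ takes time of order $n^2$. To keep the cost at $n$
queries per unit of time, each matrix has to serve $n^2$ systems, and this takes
dimension $n^3$.
\end{remark}

\section{Complexity Analysis}

\subsection{The Optimal Rate}

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{asm:L1} and~\ref{asm:L2}, for all $d\ge7$, $K\ge1$, $N>0$ and
$h\ge0$,
\[
\cQ_h\asymp\min\Bigl\{K,\ \sqrt{K(1+N)},\ d+d^{1/3}N,\
1+N+\frac{N^{3/2}}{\sqrt h}\Bigr\},
\]
where $K$ and $N$ are defined in \eqref{eq:KN} and the last term is omitted if $h=0$.
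The implied constants are absolute.
\end{theorem}

For fixed $L_1,L_2,\Delta$ and small $\eps$, this gives
$\cQ_0=\Theta(\min\{\eps^{-7/4},d^{1/3}\eps^{-3/2}\})$ uniformly in $d\ge7$. The
theorem remains true if one assumption is dropped and $K$ or $N$ is set to infinity,
because the surviving upper bounds do not use the dropped assumption. We derive it
from the following proposition, which is proved in Section~\ref{sec:count}.

\begin{proposition}\label{prop:hard}
There is an absolute constant $c_*>0$ such that an algorithm making $Q$ queries finds
a $(\delta/2)$-FOSP with probability at most $1/3$ in each of the following settings.
The probability includes the draw of the function.
\begin{enumerate}[(i)]
\item The function is \eqref{eq:f}, $n\le2^D$, $Q\le c_*nJ$, and at most $J/(100p)$
queries are Hessian queries.
\item The function is $\lambda\Phi$, $Q\le c_*J$, and any query may be a Hessian query.
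\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:upper}, it remains to show $\cQ_h\gtrsim F_h$. We first
record four bounds, in which $C_0$ is a large absolute constant and $n$ is a positive
integer.
\begin{enumerate}[(a)]
\item $\cQ_h\gtrsim\min\{K,N\}$.
\item If $C_0n^2\le\min\{K/N,\ d^{2/3},\ N/(h+1)\}$, then $\cQ_h\gtrsim nN$.
\item If $N\ge C_0$, $C_0n^2\le K/N$ and $C_0nN\le d$, then $\cQ_0\gtrsim nN$.
\item $\cQ_0\gtrsim\min\{\sqrt K,d\}$.
\end{enumerate}
In (a) and (d) we may assume that the right side is large, since $\cQ_h\ge1$. For (a),
take $\lambda\Phi$ with $D=6$. At accuracy $\delta/2$ both of its parameters
\eqref{eq:KN} are $\cO(J)$. Let $\bar J$ be a small multiple of $\min\{K,N\}$, and
apply Proposition~\ref{prop:hard}(ii) and the monotonicity of $\cQ_h$.

For (b) and (c), take $f$ with $D=n+6$. Its parameters are $\cO(n^2J)$ and $\cO(J)$,
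and its dimension is $\cO(np)$. Let $\bar J$ be a small multiple of $N$, and apply
Proposition~\ref{prop:hard}(i), with many phases for (b) and one phase for (c). The
hypothesis of (b) ensures $J\ge3p$ and $h\le J/(100p)$.

For (d), take $p=1$ and the quadratic $\frac12\vx^\top\mA\vx-\vb^\top\vx$, again
replacing $\mW$ and the pair by zero if $\|\mW\|>1$. Its gap is at most $1/2$, its
Hessian is constant and of norm $\cO(n^2)$, and its dimension is $\cO(n)$. By
\eqref{eq:pair}, its $(\delta/2)$-FOSPs lie in $\Ball(\vu,\delta)$.
Lemma~\ref{lem:game} shows that $n$ queries do not suffice. Take $n$ to be a small
multiple of $\min\{\sqrt K,d\}$.

We now combine these bounds. If $K\le N$, use (a). If $N\le C_0$, then $F_h=\cO(1)$
for $h\ge1$, and (d) handles $h=0$. So assume $K>N>C_0$. Then (a) gives
$\cQ_h\gtrsim N$. Together with (b) for the largest admissible $n$, if there is one,
this yields
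\[
\cQ_h\gtrsim\min\bigl\{\sqrt{KN},\ d^{1/3}N,\ N+N^{3/2}/\sqrt{h+1}\bigr\}.
\]
If $d\le N^{3/2}$, then $d\le d^{1/3}N\le N^{3/2}$, and the right side is
$\gtrsim F_h$ for every $h\ge0$. If $d>N^{3/2}$, the middle term exceeds $N^{3/2}$ and
can be dropped, which settles $h\ge1$. Finally, if $d>N^{3/2}$ and $h=0$, then
$F_0\lesssim\min\{\sqrt{KN},d\}$. This is matched by (c) with the largest admissible
$n$, or by (a) if there is none.
\end{proof}

\subsection{Counting the Queries}\label{sec:count}

When $J$ is large compared with $2^D$, an algorithm will pass some gates by luck. We
show that a fast algorithm must pass many gates cheaply, while each fixed gate is
unlikely to be passed cheaply.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Fix the seed, so that the algorithm is deterministic. We may assume that it is defined
for all sequences of answers and makes exactly $Q\ge1$ queries. We prove (i) first.

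\medskip\noindent\emph{Step 1: truncation at a gate.}
For a locked gate $j$, let $\cA_j=\supp w_j\times\Ball(\vu_j,2\delta)$. We regard
$\cB_j$ and $\supp w_j$ also as sets of triples with $\vx$ unrestricted. Obtain $f_j$
from $f$ as follows. For $s\le s_j$, replace $\beta((\vx-\vu_j)/\delta)$ by $0$. For
$s>s_j$, delete the new wells, the terms containing $g_i$ with $i\ge j$, and the terms
containing $w_i$ with $i>j$. The two pieces agree to third order at $s=s_j$. The
function $f_j$ depends on the channel only through $\cF_j$, and it involves neither
$\vu_j$ nor the pairs of later gates.

We claim that $f=f_j$ outside the closed set $\cA_j\cup\cB_j$. Outside $\cA_j$ we have
$g_j\,\beta((\vx-\vu_j)/\delta)=0$, which settles $s\le s_j$. For
$s_j<s\le s_j+\ell_0$ the only new well is the active one, and $g_j$ cancels it. For
later $s$, the deleted terms vanish outside $\cB_j$. Here we use that
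\begin{equation}\label{eq:order}
\supp w_i\subset\cB_j\qquad(i>j).
\end{equation}
Indeed, since $M_1=1$, the level-one platform around gate $i$ has center $\vz_i$ and
is new for $j$.

In the run on $f$, let $\tau_j$ be the index of the first query in $\cA_j\cup\cB_j$,
and let $\pi_j$ be the index of the first query in $\supp w_j$. Either is $\infty$ if
there is no such query. By the claim, the runs on $f$ and $f_j$ make the same queries
up to and including query $\tau_j$.

\medskip\noindent\emph{Step 2: a successful run passes many gates cheaply.}
Call a locked gate $j$ \emph{cheap} if $\tau_j\le Q$ and the run on $f$ satisfies the
following.
\begin{enumerate}[(C1)]
\item For each integer $i\ge0$, at most $10^4\,2^{1.01i}Q/J$ queries have
$1\le\lag_j(s)\le2^i$.
\item At most $np$ queries have their time in the phase of $j$, and none of these is
a Hessian query.
\item $\tau_j<\pi_j+n$.
\end{enumerate}
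Suppose that the run succeeds. By Lemma~\ref{lem:f} it queries a point of $\cZ$, so
$\tau_j\le Q$ for all locked $j$. A query has $1\le\lag_j(s)\le2^i$ for at most $2^i$
values of $j$. Hence (C1) fails for at most
$10^{-4}J\sum_{i\ge0}2^{-0.01i}\le0.015J$ gates. Condition (C2) fails in at most
$Q/(np)+J/(100p)$ phases, and so for at most $Q/n+J/100$ locked gates. By
\eqref{eq:order}, $\pi_i\ge\tau_j$ for $i>j$. The intervals $[\pi_j,\tau_j)$ are
therefore disjoint, and (C3) fails for at most $Q/n$ gates. If $c_*\le0.01$, these
counts sum to less than $J/12$. So at least half of the locked gates are cheap.

It now suffices to show that each fixed locked gate $j$ is cheap with probability at
most $0.16$. Markov's inequality then bounds the success probability by $0.32$.

\medskip\noindent\emph{Step 3: query $\tau_j$ lies in $\cB_j$.}
Condition on $\cF_j$ and on all matrices and pairs. This fixes the run on $f_j$. For
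each $i\ge0$, mark the first $\lfloor10^4\,2^{1.01i}Q/J\rfloor$ queries of that run
with $2^{i-1}<\lag_j(s)\le2^i$, or all of them if there are fewer. If $j$ is cheap and
query $\tau_j$ lies in $\cB_j$, then that query is marked, by (C1). By
Lemma~\ref{lem:hidden}, the probability that some marked query lies in $\cB_j$ is
\[
\lesssim\frac QJ\,2^{-D}\sum_{i\ge0}2^{1.01i-1.03i}\lesssim c_*n2^{-D}\le c_* .
\]
This is at most $0.1$ if $c_*$ is small enough.

\medskip\noindent\emph{Step 4: query $\tau_j$ lies in $\cA_j$.}
We build a player for the Matrix Game, in which $\mW$ is the matrix of the phase of
$j$ and the fresh pair is $(\vb_j,\vu_j)$. The player samples the channel and the
other phases itself. It generates the pairs of the earlier locked gates of this phase
with at most $(C_1+1)np$ products. Then it runs the algorithm on $f_j$, acting as if
$\|\mW\|\le1$.

A query whose time is outside the phase can be answered without $\mW$, even if it is
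a Hessian query. An ordinary query $(s,\vy,\vx)$ inside the phase is answered with the
single product $\mW\vx$. The vector $\vb_j$ is not needed before the first query in
$\supp w_j$, and the player starts Stage 2 just before answering that query. The
player gives up if a budget runs out or a Hessian is requested inside the phase.

Suppose that $\|\mW\|\le1$, that $j$ is cheap, and that query $\tau_j$ lies in
$\cA_j$. Then $\pi_j\le\tau_j$. By (C2) and (C3), the player reaches query $\tau_j$
and submits its $\vx$ in Stage 2, and so wins. By Lemma~\ref{lem:game}, the
probability that $j$ is cheap with query $\tau_j$ in $\cA_j$ is at most $0.06$. This
proves (i).

\medskip
For (ii), drop $\vx$, take $n=1$, and treat every gate as locked. Let
$\cA_j=\supp w_j$. Let $f_j$ be $\lambda(\Phi+g_j)$ for $s\le s_j$, and $\lambda\Phi$
without its new wells for $s>s_j$. Replace (C2) and (C3) by the condition that no
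query has its time in gate $j$. This condition fails for at most $Q$ gates and rules
out the case in Step 4. The rest of the proof is unchanged.
\end{proof}

\section{Discussion on the Dimension and Concluding Remarks}\label{sec:disc}

For fixed $L_1,L_2,\Delta$, Theorem~\ref{thm:main} shows that the rate $\eps^{-7/4}$
can be improved exactly when $d=o(\eps^{-3/4})$. It also locates the bound
of~\cite{JMP24}. The geometric mean of $\eps^{-7/4}$ and $d^{1/3}\eps^{-3/2}$ is
$d^{1/6}\eps^{-13/8}$, and the three quantities coincide at $d=\eps^{-3/4}$. So the
smallest power of $d$ that can accompany $\eps^{-13/8}$ is $d^{1/6}$. In any fixed
dimension $d\ge7$ the complexity is $\Theta(\eps^{-3/2})$, even if every query returns
the Hessian.

Some restriction on $d$ is necessary. By~\cite[Theorem~4]{OPW26}, for $d\le5$ a
randomized algorithm finds an $\eps$-FOSP with $\cO(K^{0.95})$ expected queries under
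Assumption~\ref{asm:L1} alone, whereas $F_0\asymp K$ when $N=K$. We do not decide
whether the formula holds for $d=6$. In that dimension, even without
Assumption~\ref{asm:L2}, the bounds of~\cite{OPW26} match only up to logarithmic
factors. Finally, our constants are very large, and we count queries only, not
arithmetic operations.

\appendix
\section*{Appendix}

\section{Proof of Proposition~\ref{prop:upper}}\label{app:upper}

Gradient descent with step $1/L_1$ lowers $f$ by at least $\eps^2/(2L_1)$ at each
point that is not an $\eps$-FOSP, so it uses $\cO(K)$ queries.

For the other terms, put $\rho=\sqrt{\eps/(3L_2)}$ and run
$E=\lceil3\Delta/(\rho\eps)\rceil\lesssim1+N$ episodes of $T$ steps. Let $\mathsf P$
be the projection onto $\Ball(0,\rho/T)$. Starting from $\vx_0=\vv_0=0$, step $i$ uses
a symmetric matrix $\mB_i$ and sets
\begin{gather*}
\hat\vg_i=\nabla f(\vx_{i-1}+\tfrac12\vv_{i-1})+\tfrac12\mB_i(\vd_i-\vv_{i-1}),\qquad
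\vd_i=\mathsf P(\vv_{i-1}-\eta\hat\vg_i),\\
\vw_i=\vx_{i-1}+\tfrac12\vd_i,\qquad\vg_i=\nabla f(\vw_i),\qquad
\vv_i=\mathsf P(\vv_{i-1}-\eta\vg_i),\qquad\vx_i=\vx_{i-1}+\vd_i .
\end{gather*}
The equation for $\vd_i$ is the optimality condition of a quadratic over the ball, so
it has a solution. Suppose $\|\mB_i-\nabla^2f\|\le\Gamma$ on
$\Ball(\vx_{i-1},\rho/T)$, and take $\eta=2/\Gamma$. Then
$\eta\|\vg_i-\hat\vg_i\|\le\|\vd_i-\vv_{i-1}\|$. For $\|\vu\|\le\rho/T$, the two
projection inequalities and Young's inequality give
\[
2\eta\langle\vg_i,\vd_i-\vu\rangle\le\|\vv_{i-1}-\vu\|^2-\|\vv_i-\vu\|^2
+\eta^2\|\vg_i-\hat\vg_i\|^2-\|\vd_i-\vv_{i-1}\|^2 .
\]
Hence $\sum_i\langle\vg_i,\vd_i-\vu\rangle\le\Gamma\rho^2/T^2$ over an episode. Let
$\bar\vg$ and $\bar\vw$ be the episode averages. Taylor expansion gives
$f(\vx_i)-f(\vx_{i-1})\le\langle\vg_i,\vd_i\rangle+L_2\|\vd_i\|^3/24$ and
$\|\nabla f(\bar\vw)\|\le\|\bar\vg\|+L_2\rho^2/2$. Choose $\vu$ of length $\rho/T$
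opposite to $\bar\vg$, and average over the episodes. Some episode has
\[
\|\nabla f(\bar\vw)\|\le\frac{\Delta}{E\rho}+\frac{\Gamma\rho}{T^2}+L_2\rho^2\le\eps
\qquad\text{for }T=\bigl\lceil\sqrt{3\Gamma\rho/\eps}\,\bigr\rceil .
\]
Querying every $\bar\vw$, we use $\cO(ET)$ queries besides those that produce $\mB_i$.

With $\mB_i=0$ and $\Gamma=L_1$, first enlarge $L_2$ if necessary so that $N\ge1$. The
cost is then $\cO(N+\sqrt{KN})$. Since $\min\{K,N\}\le\sqrt{KN}$, this method or
gradient descent attains the second term of \eqref{eq:F}.

Alternatively, refresh $\mB_i$ at the current point once every $e$ episodes, to within
$L_2\rho$ of the Hessian. This takes one Hessian query, or $d+1$ gradients by
symmetrized finite differences with increment $\rho/\sqrt d$. We may take
$\Gamma=(e+2)L_2\rho$, so $T=\lceil\sqrt{e+2}\,\rceil$, and there are
$\lceil E/e\rceil$ refreshes. Finite differences with $e=\lceil d^{2/3}\rceil$ give
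the third term. Hessian queries with $e=\lceil E/h\rceil$ give the fourth. \qed

\section{Proofs for the Channel}\label{app:channel}

\subsection{Durations, Positions and Depths}

Let $G_k=M_1\cdots M_k$ be the number of gates in a call of level $k$, with $G_0=1$,
and let $P_k$ be the duration of such a call. The ratios $r_k/r_{k-1}$ grow doubly
exponentially, so the ceilings in $M_k$ cost only a constant factor in total. Also
$P_0=5\ell_0$ and $P_k=M_kP_{k-1}+3\ell_k$, so
$P_k/G_k=5\ell_0+3\sum_{1\le i\le k}\ell_i/G_i$. Since
$\sum_ir_i^{-0.01}=\cO(1)$, we obtain
\begin{equation}\label{eq:duration}
G_k\asymp P_k\asymp r_k^{1.23},\qquad J\asymp\bar J,\qquad S+r_{k_*}\lesssim J .
\end{equation}

In a call of level $k\ge1$ we have $\|\vc_i-\vc\|\le r_k/2$ and
$\|\vc_i-\vc_{i-1}\|\le3\ell_{k-1}$. It follows that every glide of level $k\ge0$
changes the center and the radius by $\cO(\ell_k)$.

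While a call runs, say that it \emph{owns} the active well and all platforms made
since it began. The following two facts hold.
\begin{enumerate}[(P1)]
\item During Steps 2 and 3 of a call, every well it owns, other than its own
platform, is supported in the interior of the core of that platform.
\item At each time, the wells owned by a non-root call of level $k$ are supported in
$\Ball((1-\theta)\vc+\theta\vc',3r_k)$ for a deterministic $\theta\in[0,1]$.
\end{enumerate}
Indeed, (P2) is clear for gates. At level $k-1$ it implies (P1) at level $k$, because
$r_k/2+3r_{k-1}<r_k$. This gives (P2) at level $k$ with $\theta=0$ during Steps 1--3.
During Step 4, take $\theta$ to be the glide parameter and use
$\|\vc_{M_k}-\vc\|\le r_k/2$.

The total depth owned by a non-root call of level $k$ is $r_{k+1}$ plus twice the time
since its parent's split. In particular, every split is legal. By
\eqref{eq:duration}, this depth is $\cO(1)$ if $k=0$. For $k\ge1$ it is
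\begin{equation}\label{eq:owned}
\lesssim r_{k+1}^{1.23}=r_k^{1.5621}\le r_{k-1}^2,
\end{equation}
because $1.23\cdot1.27^2<2$. The root's depth is also $\cO(r_{k_*-1}^2)$. The platform
of a call has radius $r_k$. During Steps 1, 3 and 4, the active well has radius in
$[r_{k-1},r_k]$ and depth at least $r_k$. Therefore
\begin{equation}\label{eq:depth}
a\lesssim r^2\ \text{ for every well},\qquad a\ge r\ \text{ for the active well when }
s\ge0 .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:regular}}

We have $\Phi(0,0)=-r_{k_*}$ and $\Phi\ge-1-r_{k_*}-2(S+1)$. Together with
\eqref{eq:duration}, this proves the claims about $J$ and the values of $\Phi$.

\medskip\noindent\emph{Smoothness.}
The first three derivatives of $\theta$ vanish at both ends of an operation. There,
$U$ agrees to third order with the function in which only the active depth changes,
at rate $2$. That function is unaffected by a split or by the removal of an empty
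platform. So $U$ is $C^3$, and it suffices to bound its derivatives in the interior
of an operation.

Consider a well of current radius $r$ that takes part in an operation of level $k$.
We have $r\le\ell_k$. A glide moves the center and radius by $\cO(\ell_k)$, and an
absorption transfers depth $\cO(r^2)$ by \eqref{eq:owned}. Hence the time derivatives
satisfy
\[
\|\vc^{(i)}\|+|r^{(i)}|\lesssim r^{1-i}\quad(1\le i\le3),\qquad
|a^{(i)}|\lesssim r^{2-i}\quad(0\le i\le3).
\]
After dividing $s$ and $\vy$ by the current value of $r$, and the depth by $r^2$, all
of these quantities are $\cO(1)$. So the derivatives of order $i\le3$ of the well in
$(s,\vy)$ are $\cO(r^{2-i})$. The same holds for an idle platform, by
\eqref{eq:depth}.

An idle platform is locally constant outside the shell $r\le\|\vy-\vc\|\le2r$, and by
(P1) these shells are disjoint. Thus at most three wells have a nonzero derivative at
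any point: the active well, the platform being absorbed, and one idle platform. This
bounds the second and third derivatives of $U$ by $\cO(1)$, for any number of levels.
Where $\hat s\ne s$, the function $U(\hat s,\vy)$ is a fixed well plus
$2\hat s\,\beta((\vy-\vc)/r)$ or $2(\hat s-S)\beta((\vy-\vc)/r)$, with a bounded
coefficient, so the bounds persist. The other terms of \eqref{eq:Phi} are $C^3$ with
bounded second and third derivatives.

\medskip\noindent\emph{Gradient.}
It suffices to prove, outside $\cZ$, that
\begin{equation}\label{eq:drift}
|\partial_s\Phi|\ge1-C\|\nabla_\vy\Phi\|
\end{equation}
for an absolute constant $C$. Let the active well have parameters $(\vc,r,a)$, and put
\[
b=\beta\Bigl(\frac{\vy-\vc}r\Bigr),\qquad
\omega=\frac ar\Bigl\|\nabla\beta\Bigl(\frac{\vy-\vc}r\Bigr)\Bigr\| .
\]

First let $0\le s\le S$. By (P1), the platforms and $V$ have zero $\vy$-gradient on
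the support of the active well. The only exception occurs in Step 1 of a call, for the
platform of that call and, in the root, for $V$. These are concentric with the active
well, and their contributions to $\nabla_\vy\Phi$ point radially outward, as does its
own. So, by \eqref{eq:steep} and \eqref{eq:depth},
\[
\|\nabla_\vy\Phi\|\ge\omega\ge\frac ar\min\{b,1-b\}\ge\min\{b,1-b\}.
\]
During a glide the center and radius move at speed $\cO(1)$. Hence
$|\partial_s\Phi-(1-2b)|\lesssim\omega$. Since $|1-2b|\ge1-2\omega$, we get
\eqref{eq:drift}.

During an absorption of level $k$, let $\alpha\ge0$ be the rate of transfer, and let
$b_0$ be the value of $\beta$ for the absorbed platform. Then
$\partial_s\Phi=1-2b+\alpha(b_0-b)$, and $b_0=1$ wherever $b>0$. If $b\le1/2$, then
$\partial_s\Phi\ge1-2\omega$. If $b>1/2$, then
\[
\partial_s\Phi=-1+(2+\alpha)(1-b)\le-1+(2+\alpha)\frac ra\,\omega .
\]
Here $\alpha\lesssim r_k^{1.5621-1.22}$ by \eqref{eq:owned}, and
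$r=r_{k-1}\le r_k^{0.79}$. Also $a\ge2M_kP_{k-1}\gtrsim r_k^{1.23}$. Thus
$\alpha r/a\lesssim1$, and \eqref{eq:drift} follows.

For $s<0$ there is a single well, concentric with $V$. We have
$\partial_s\Phi=-1+2(1-b)\,d\hat s/ds$ and
$\|\nabla_\vy\Phi\|\ge\|\nabla V\|=1-b$, which gives \eqref{eq:drift}. For $s>S$ the
only platform is that of the root, and it has depth $0$. So $\partial_s\Phi=1$ outside
$\cZ$. \qed

\subsection{Proof of Lemma~\ref{lem:hidden}}

Put in $\cF_j$ all vectors drawn by calls that end before gate $j$ begins. For each
call of level $k\ge1$ that contains gate $j$, say in its child $i_0$, add the vectors
$\vzeta_i$ with $i<i_0$ and the knots at positions less than $i_0+t_{k-1}$. These
determine $\vc_0,\dots,\vc_{i_0-1}$, by induction from the root. The exit point of a
call containing gate $j$ is not used before time $s_j$. So $\cF_j$ determines the
schedule up to $s_j$ and all old wells. Call the remaining vectors \emph{fresh}.

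We use a volume comparison. Suppose that a random point equals $\alpha$ times a vector
uniform in a ball of radius $\rho$, plus an independent vector. Then it lies within
distance $\rho'$ of $\vy$ with probability at most $(\rho'/(\alpha\rho))^D$.

We may assume $s\ge s_j+\ell_0$. Among the calls containing gate $j$, take the one of
lowest level $k$ whose closed time interval contains $s$. If $s>S$, take the root. If
$k=0$, the only new well sits at the exit point of the gate, which contains a fresh
$\vzeta$. The probability is then at most $(2r_0/\ell_0)^D$, and $\lag_j(s)=1$.

Let $k\ge1$, and write $r=r_{k-1}$, $\ell=\ell_{k-1}$ and $t=t_{k-1}$. Let $i>i_0$ be
the child running at time $s$, or let $i=M_k$ if all children have ended. Then
\[
\lag_j(s)\le(i-i_0+1)G_{k-1}\le G_k .
\]

Suppose that Step 4 has not begun. By (P2), the new wells are supported within
distance $3r$ of
\[
(1-\theta)\vc_{i-1}+\theta\vc_i
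=\vc+\vgamma(i-1+\theta)+(1-\theta)\vzeta_{i-1}+\theta\vzeta_i ,
\]
where $\theta=1$ if all children have ended. Some fresh $\vzeta$ has weight at least
$1/2$ in this sum, so the probability is at most $(6r/\ell)^D$. If $i\ge i_0+2t$, then
$\vgamma(i-1+\theta)$ is a convex combination of two fresh knots, so the probability
is also at most $(24r/r_k)^D$.

During Step 4 the only new well has center $(1-\theta)\vc_{M_k}+\theta\vc'$, and its
support has radius at most $4\max\{(1-\theta)r,\theta r_k\}$. If the first entry is
the larger, we use the randomness of $\vc_{M_k}$ as above. This gives $(4r/\ell)^D$,
and also $(32r/r_k)^D$ when $i\ge i_0+2t$. Otherwise we use the fresh $\vzeta$ that
the parent call placed in $\vc'$, which gives $(4r_k/\ell_k)^D$.

By \eqref{eq:duration}, in every case the probability is at most $(32x)^D$, where one
of the following holds:
\begin{align*}
x&=r^{-0.22} &&\text{and}\quad \lag_j(s)\le2tG_{k-1}\lesssim r^{1.28};\\
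x&=r^{-0.27} &&\text{and}\quad \lag_j(s)\le G_k\lesssim r^{1.5621};\\
x&=r_k^{-0.22} &&\text{and}\quad \lag_j(s)\le G_k\lesssim r_k^{1.23}.
\end{align*}
Since $32x\le1/2$ and $D\ge6$, we have $(32x)^D\lesssim2^{-D}x^6$. Finally,
$x^6\lesssim\lag_j(s)^{-1.03}$, because $1.03\cdot1.28<1.32$ and
$1.03\cdot1.5621<1.62$. \qed

\section{Proofs for the Linear Systems}\label{app:systems}

To construct $\psi$, let $T_e$ be the Chebyshev polynomial of degree $e$, and define
$\psi$ by
\[
1-(1+\kappa t)\psi(t)=T_e(1-2t)/T_e(1+2/\kappa).
\]
The right side equals $1$ at $t=-1/\kappa$, so $\psi$ is a polynomial. Its error on
$[0,1]$ is at most $2(1+2/\sqrt\kappa)^{-e}$, which is below $\delta/2$ for some
$e=\cO(n)$.

Let $\Pi$ be the orthogonal projector onto $\ker\mW$, which has dimension $R$ almost
surely. The next estimate is contained in~\cite[Section~5]{WZZ26}. We include a proof.

\begin{lemma}\label{lem:kernel}
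Let $\vv_1,\vv_2,\dots$ be orthonormal, where $\vv_{i+1}$ is a function of
$\mW\vv_1,\dots,\mW\vv_i$ and of randomness independent of $\mX$. Then
$\E\|\Pi\vv_{i+1}\|^2\le2R/m$ for $0\le i\le m/2$.
\end{lemma}

\begin{proof}
Fix the independent randomness. Let
$\mathcal V_i=\operatorname{span}(\vv_1,\dots,\vv_i)$ and
$\mathcal U_i=\mX\mathcal V_i$. After step $i$, reveal $\mX$ on $\mathcal V_i$ and
$\mX^\top$ on $\mathcal U_i$. This determines $\mW\vv_1,\dots,\mW\vv_i$, and all of
$\mX$ except its compression $\mX_i:\mathcal V_i^\perp\to\mathcal U_i^\perp$.

By induction, $\mX_i$ is conditionally a standard Gaussian matrix of size
$(m-R-i)\times(m-i)$. Indeed, step $i+1$ first reveals the column $\mX_i\vv_{i+1}$,
which is almost surely nonzero. Its direction $\ve$ extends $\mathcal U_i$ to
$\mathcal U_{i+1}$. The step then reveals the components of the other columns along
$\ve$. By rotation invariance, what remains is standard Gaussian and independent of
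both.

So $\ker\mX_i$ is conditionally a uniformly random $R$-dimensional subspace of
$\mathcal V_i^\perp$. Let $\Pi_i$ be the projector onto it. If $\mX\vw=0$, the
projection of $\vw$ onto $\mathcal V_i^\perp$ lies in $\ker\mX_i$. As
$\vv_{i+1}\in\mathcal V_i^\perp$, this gives
$|\langle\vv_{i+1},\vw\rangle|\le\|\Pi_i\vv_{i+1}\|\|\vw\|$. Hence
$\E\|\Pi\vv_{i+1}\|^2\le\E\|\Pi_i\vv_{i+1}\|^2=R/(m-i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
We use two standard facts about an $(m-R)\times m$ Gaussian matrix:
$\Pr(\|\mX\|>3\sqrt m)\le e^{-m/2}$ \cite[Theorem~II.13]{DS01}, and
$\E\tr(\mX\mX^\top)^{-1}=(m-R)/(R-1)$ \cite[Proposition~10.1]{HMT11}. So the event
$\mathcal E=\{\|\mW\|\le1\}$ has probability at least $0.99$, and the pseudoinverse
satisfies $\E\tr\mW^+\le18\nu^2R$.

Give the player $\vxi$ at the start of Stage 2, and let it compute $\vb$ with $n$
extra products. After orthonormalizing and padding, we may assume that its requests
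are $\vv_1,\dots,\vv_q$ in Stage 1 and $\vv_{q+1},\dots,\vv_{q+2n}$ in Stage 2. Their
span $\mathcal V$ contains every vector originally submitted. Note that
$q+2n\le m/2$, and that $(\mW,\vv_1,\dots,\vv_q)$ is independent of $\vxi$.

Let $\vz=\Pi\vxi$. We have $\phi(0)=1$, and on $[0,1]$ we have $|\phi|\le1$,
$t\phi(t)^2\le1/(4n^2)$ and $(1+\kappa t)^2\ge4\kappa t$. With
Lemma~\ref{lem:kernel}, this gives
\begin{align*}
\E\bigl[1_{\mathcal E}\|\phi(\mW)\vxi\|^2\bigr]&\le1+\frac{18\nu^2}{4n^2}<3\cdot10^6,&
\E\sum_{i\le q}\langle\vv_i,\vz\rangle^2&\le\frac{2q}m,\\
\E\bigl[1_{\mathcal E}\|\mA^{-1}\phi(\mW)\vxi-\vz\|^2\bigr]&\le\frac{18\nu^2}{4\kappa}<10^{-4},&
\E\sum_{i>q}\|\Pi\vv_i\|^2&\le\frac{4n}\nu=\frac1{200}.
\end{align*}
Also, $\|\vz\|^2$ has mean $1$ and variance $2/R$. By the inequalities of Markov and
Chebyshev, for each of the following five bounds, the probability that $\mathcal E$
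holds and the bound fails is at most $0.01$:
\begin{gather*}
\|\phi(\mW)\vxi\|\le\Lambda,\qquad\|\mA^{-1}\phi(\mW)\vxi-\vz\|\le\tfrac1{10},\qquad
\|\vz\|^2\ge\tfrac12,\\
\sum_{i\le q}\langle\vv_i,\vz\rangle^2\le\tfrac18,\qquad
\sum_{i>q}\|\Pi\vv_i\|^2\le\tfrac12 .
\end{gather*}
So $\mathcal E$ and all five bounds hold with probability at least $0.94$. Assume that
they do. Since $\langle\vv_i,\vz\rangle=\langle\Pi\vv_i,\vz\rangle$,
\[
\operatorname{dist}(\vz,\mathcal V)^2\ge\|\vz\|^2-\tfrac18-\tfrac12\|\vz\|^2\ge\tfrac18 .
\]
Moreover $\Lambda\vb=\phi(\mW)\vxi$. By \eqref{eq:pair}, a winning
$\vx\in\mathcal V$ would satisfy
$\|\Lambda\vx-\vz\|\le\frac52\Lambda\delta+\frac1{10}=\frac15$. This is impossible,
because $\frac1{25}<\frac18$.
\end{proof}

\section{Proof of Lemma~\ref{lem:f}}\label{app:f}

During a gate the active well has depth $\cO(1)$. So $g_j$, $w_j$ and their
derivatives up to order three are $\cO(1)$. By (P1), the active well during gate $j$
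is supported in $\Ball(\vz_j,r_1)$, so $w_j=1$ on $\supp g_j$. The function $\varrho$
is bounded together with its first three derivatives. It satisfies $|\varrho'|\le1$,
and $\varrho(t)=t$ for $|t|\le3$. The function $t^2\chi(t)$ is nondecreasing. It
equals $t^2$ on $[0,1]$ and $4$ on $[2,\infty)$.

\medskip\noindent\emph{Smoothness and gap.}
At each time, at most one gate and one phase contribute to \eqref{eq:f}. The second
line of \eqref{eq:f} is therefore $\cO(1)$, together with its derivatives up to order
three. The function $H_l(\vx)=\chi(\|\vx\|)\,\vx^\top\mW_l\vx$ is homogeneous of
degree zero for $\|\vx\|\ge2$, and $\|\mW_l\|\le1$. So its derivatives of orders $0$
to $3$ are $\cO(1)$. The matrix term of \eqref{eq:f} equals
$\frac12\kappa^3\mu_l(s)H_l(\vx/\kappa)$, and $|\mu_l^{(i)}|\lesssim\kappa^{-i}$ in
both designs. Its derivatives of order $i$ are thus $\cO(\kappa^{3-i})$. With
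Lemma~\ref{lem:regular} and $\kappa\asymp n^2$, this gives the smoothness bounds. The
matrix term is nonnegative and $f(0)\le0$, so $f(0)-\inf f\lesssim J$.

\medskip\noindent\emph{Stationary points.}
Suppose $\|\nabla f(s,\vy,\vx)\|\le\delta/2$. By \eqref{eq:pair}, every ball
$\Ball(\vu_j,2\delta)$ lies in $\Ball(0,2)$. The matrix term is nondecreasing along
rays from $\vx=0$. So if $\|\vx\|>2$, then
$\langle\nabla_\vx f,\vx\rangle\ge\|\vx\|^2-\|\vx\|>\|\vx\|$, which is impossible.
Hence $\|\vx\|\le2$, and near $\vx$ the factor $\chi$ equals $1$ and $\varrho$ acts as
the identity.

Suppose next that $g_j(s,\vy)>0$ for a locked gate $j$, which lies in phase $l$. Then
$w_j=\mu_l=1$. With $\mA=\mI+\kappa\mW_l$ and $\vx^*=\mA^{-1}\vb_j$, we have
\[
\nabla_\vx f=\mA(\vx-\vx^*)+\alpha(\vx-\vu_j)\qquad\text{for some }\alpha\ge0 .
\]
If $\|\vx-\vu_j\|>\delta$, then \eqref{eq:pair} gives $\|\vx-\vx^*\|>\delta/2$ and
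$\langle\vx-\vu_j,\vx-\vx^*\rangle>0$. Taking the inner product with $\vx-\vx^*$ then
yields $\|\nabla_\vx f\|>\delta/2$, a contradiction. So
$\beta((\vx-\vu_j)/\delta)=1$. If instead $g_j(s,\vy)=0$, then
$\nabla g_j(s,\vy)=0$, because $g_j\ge0$. In both cases the term containing $g_j$
contributes nothing to the gradient in $(s,\vy)$.

The terms containing $\mu_l$ and $w_j$ contribute $\cO(1)$ to that gradient, since
$\|\vx\|\le2$ and $\kappa|\mu_l'|\lesssim1$. Hence
$\lambda\|\nabla\Phi(s,\vy)\|\le C$ for an absolute constant $C$ that does not depend
on $\lambda$. The same inequality holds at a $(\delta/2)$-FOSP of $\lambda\Phi$. For
$\lambda$ large enough, Lemma~\ref{lem:regular} forces $(s,\vy)\in\cZ$. \qed

\begin{thebibliography}{BHSW20}\small

\bibitem[ABSZ25]{ABSZ25} D. Adil, B. Bullins, A. Sidford, and C. Zhang. Balancing
gradient and Hessian queries in non-convex optimization. \emph{NeurIPS}, 2025.
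arXiv:2510.20786.

\bibitem[BHSW20]{BHSW20} M. Braverman, E. Hazan, M. Simchowitz, and B. Woodworth. The
gradient complexity of linear regression. \emph{COLT}, 2020. arXiv:1911.02212.

\bibitem[BM24]{BM24} S. Bubeck and D. Mikulincer. How to trap a gradient flow.
\emph{SIAM J. Comput.}, 53(4):803--824, 2024.

\bibitem[CDHS17]{CDHS17} Y. Carmon, J. C. Duchi, O. Hinder, and A. Sidford. ``Convex
until proven guilty'': dimension-free acceleration of gradient descent on non-convex
functions. \emph{ICML}, 2017.

\bibitem[CDHS20]{CDHS20} Y. Carmon, J. C. Duchi, O. Hinder, and A. Sidford. Lower
bounds for finding stationary points I. \emph{Math. Program.}, 184:71--120, 2020.

\bibitem[CLLZ26]{CLLZ26} L. Chen, C. Liu, L. Luo, and J. Zhang. Faster Newton methods
for convex and nonconvex optimization in gradient complexity. \emph{COLT}, 2026.
arXiv:2501.17488.

\bibitem[CMO23]{CMO23} A. Cutkosky, H. Mehta, and F. Orabona. Optimal stochastic
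non-smooth non-convex optimization through online-to-non-convex conversion.
\emph{ICML}, 2023.

\bibitem[DCJ23]{DCJ23} N. Doikov, E. M. Chayti, and M. Jaggi. Second-order
optimization with lazy Hessians. \emph{ICML}, 2023.

\bibitem[DS01]{DS01} K. R. Davidson and S. J. Szarek. Local operator theory, random
matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces},
vol.~I, 2001.

\bibitem[HMT11]{HMT11} N. Halko, P.-G. Martinsson, and J. A. Tropp. Finding structure
with randomness. \emph{SIAM Review}, 53(2):217--288, 2011.

\bibitem[HZ25]{HZ25} A. Hollender and M. Zampetakis. The computational complexity of
finding stationary points in non-convex optimization. \emph{Math. Program.},
213:281--341, 2025.

\bibitem[JMP24]{JMP24} R. Jiang, A. Mokhtari, and F. Patitucci. Improved complexity
for smooth nonconvex optimization: a two-level online learning approach with
quasi-Newton methods. arXiv:2412.02175, 2024.

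\bibitem[LL23]{LL23} H. Li and Z. Lin. Restarted nonconvex accelerated gradient
descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity.
\emph{JMLR}, 24, 2023.

\bibitem[Mar25]{Mar25} N. Marumo. Parameter-free accelerated quasi-Newton method for
nonconvex optimization. arXiv:2512.09439, 2025.

\bibitem[MP26]{MP26} A. Mokhtari and F. Patitucci. Improved gradient complexity for
quasi-Newton proximal extragradient methods via certified curvature reuse.
arXiv:2610.40608, 2026.

\bibitem[OPW26]{OPW26} W. Ou, A. Paudice, and X. Wang. Finding stationary points in
fixed dimension: the optimality of gradient descent and the power of randomization.
arXiv:2612.42959.

\bibitem[WZZ+26]{WZZ26} W. Wu, H. Zhang, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li,
and Z. Lin. Gradient--Hessian query tradeoffs: matching lower bounds in logarithmic
dimension. arXiv:2610.22208, 2026.

\bibitem[Zho26]{Zho26} D. Zhou. Sharp first-order lower bounds for higher-order smooth
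nonconvex optimization. arXiv:2606.05438, 2026.

\bibitem[ZLS26]{ZLS26} H. Zhou, C. Liu, and T. Suzuki. Gradient descent is optimal for
nonconvex optimization when $d\ge7$. arXiv:2612.39689, 2026.

\bibitem[ZSS26]{ZSS26} H. Zhou, M. Sugiyama, and T. Suzuki. Finding stationary points
under higher-order smoothness: trapping algorithms and first-order lower bounds.
arXiv:2610.02791, 2026.

\bibitem[ZWZ+26]{ZWZ26} H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li,
and Z. Lin. Matching lower bounds for randomized first-order methods in
Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245, 2026.

\end{thebibliography}
\end{document}
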